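\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ed}{\mathfrak{e}}
\newcommand{\Hk}{\mathcal{H}_k}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Osc}{\operatorname{Osc}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\allowdisplaybreaks[2]

\begin{document}

\title[Large-scale analyticity for random elliptic operators]
{Large-scale analyticity and unique continuation for random elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider harmonic functions for uniformly elliptic i.i.d.\ conductances on $\Z^d$, $d\geq2$, with a H\"older continuous distribution function. We prove that they are analytic on large scales: the $C^{k,\alpha}$ excess-decay estimate holds with the constant $C^{k+1}$, for all $k$ simultaneously, on all scales $r\geq k\log^Ck$ above one random radius. On the same scales we obtain three-sphere and doubling inequalities, for which this range is optimal up to the logarithm.

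The main step is a Carleman estimate which holds with high probability for every weight that is strictly superharmonic for the $d$-Laplacian. It is produced by the randomness, and for $d\geq3$ it is false for the homogenized operator. It also yields a Liouville principle beyond polynomial growth: a harmonic function of order less than $1-1/d$ which is bounded on a wedge is constant. For the homogenized operator such a statement fails at every order above $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with $a$-harmonic functions on $\Z^d$, $d\geq2$, that is, with solutions of
\begin{equation}\label{Eq}
Lu(x):=\nabla^*a\nabla u(x)=\sum_{y\sim x}a(xy)\big(u(x)-u(y)\big)=0.
\end{equation}
The conductances $a(\ed)$ of the edges $\ed$ are independent and identically distributed with values in $[\lambda,1]$, where $\lambda>0$. We assume that for some $\beta>0$ and $C_0<\infty$
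\begin{equation}\label{Holder}
\Prob\big[s\leq a(\ed)\leq s+h\big]\leq C_0h^\beta\qquad\text{for all }s\in\R,\ h>0.
\end{equation}
Any law with a bounded density qualifies, and the contrast $1/\lambda$ is arbitrary. A Euclidean harmonic function is approximated by harmonic polynomials with an error that is exponentially small in their degree, and it obeys the three-sphere and doubling inequalities which quantify unique continuation. We ask how much of this survives for \eqref{Eq}.

For each fixed degree the answer is known. Avellaneda and Lin \cite{AL} identified the solutions of polynomial growth of periodic equations, and Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY} asked for a random counterpart. Following the first-order theory of Armstrong and Smart \cite{AS} and of Gloria, Neukamm and Otto \cite{GNO}, Fischer and Otto \cite{FO} proved a large-scale $C^{k,\alpha}$ excess-decay estimate and the Liouville principle of every order $k$. For $C^{k,1}$ estimates see \cite{AKM} and, on the lattice and on percolation clusters, \cite{AD}. The constants in these estimates depend on $k$ in an unspecified way.

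In the periodic case, Armstrong, Kuusi and Smart \cite{AKS} went on to prove \emph{large-scale analyticity}: the constant is $C^k$ on all scales $r\geq Ck$. From this they deduced a doubling inequality down to the optimal scale \cite{AKS2}, improving on \cite{LS,KZZ}. For the lattice Laplacian see \cite{GM}. The periodic argument rests on bounded correctors of all orders, which do not exist in a random medium. To our knowledge, no comparable result has been available for random coefficients. The unique continuation theorems of \cite{DS,LZ} for lattice Schr\"odinger operators and of \cite{BCG} for planar graphs are of a different kind: they bound from below the number of sites at which a solution is not small.

The difficulty can be described heuristically. At radius $r$, a solution of degree $k$ oscillates with wavelength $\ell=r/k$. Between $r$ and $2r$ it crosses $k$ wavelengths, and each contributes a random error which is only algebraically small in $\ell$. Once $k$ exceeds a certain power of $\ell$, the accumulated error is no longer small, and the homogenized equation ceases to describe the solution. Nor can one expect help from a deterministic theory, since unique continuation fails for H\"older coefficients in dimension three \cite{Plis}.

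We prove large-scale analyticity and quantitative unique continuation nevertheless, down to wavelengths $\ell=\log^Ck$; see Theorems \ref{Analyticity} and \ref{ThreeSphere}. The reason turns out to be a new effective law. At high frequencies, $\log|u|$ obeys the comparison principle for the \emph{$d$-Laplacian}
\[
\Delta_d\varphi:=\operatorname{div}\big(|D\varphi|^{d-2}D\varphi\big),
\]
see Theorem \ref{Carleman}. Since $\log|x|$ is $d$-harmonic, the three-sphere inequality follows with the Euclidean exponents. For $d\geq3$, Euclidean harmonic functions do not obey this comparison principle. Accordingly, the agreement between random and Euclidean Liouville principles found in \cite{FO} does not persist for stretched exponential growth; see Corollary \ref{Liouville}.

Our method has limits. It uses \eqref{Holder} in an essential way, so laws with atoms are not covered. We do not treat equations on $\R^d$, and we do not know whether the logarithm in the minimal radius can be removed.

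We shall rely on four known facts. Let $p_t$ be the kernel of $e^{-tL}$. For a finite set $\Omega$, let $L^\Omega$ be the operator $L$ with zero Dirichlet conditions outside $\Omega$, and let $G^\Omega$ be its inverse.

\smallskip\noindent(F1) \emph{Heat kernel bounds} \cite{SZ}. With $T=\max\{1,t\}$ we have $p_t(x,y)\leq CT^{-d/2}e^{-|x-y|/\sqrt T}$. Consequently, the random walk generated by $-L$ travels a distance $\rho$ before time $t$ with probability at most $Ce^{-c\rho/\sqrt T}$.

\smallskip\noindent(F2) \emph{De Giorgi--Nash--Moser theory} \cite{Del}. The inequalities of Caccioppoli and Harnack hold. If $h$ is $a$-harmonic in $B_\rho$ and $1\leq s\leq\rho/2$, then
\[
\osc_{B_s}h\leq C(s/\rho)^c\rho^{1-d/2}\|\nabla h\|_{\ell^2(B_\rho)}.
\]
For $x,y\in B_{\rho/2}$ we have $G^{B_\rho}(x,y)\geq c\rho^{2-d}$, and $G^{B_\rho}(x,y)\leq C\rho^{2-d}$ if $|x-y|\geq\rho/8$.

\smallskip\noindent(F3) \emph{Local limit theorem} \cite[Theorem 1]{DG}. Let $\bar p_t$ be the heat kernel of the homogenized operator $\bar a\Delta$ on $\R^d$. There are random times $\mathcal T(y)\geq1$ with $\Prob[\mathcal T(y)>t]\leq Ce^{-ct^c}$ such that
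\[
|p_t(x,y)-\bar p_t(x-y)|\leq Ct^{-d/2-1/4}e^{-|x-y|/(2\sqrt t)}\qquad\text{for }t\geq\mathcal T(y),\ x\in\Z^d.
\]
The reference covers $|x-y|\leq t$; the remaining range follows from (F1).

\smallskip\noindent(F4) \emph{Regularity of fixed order} \cite[Theorem 2]{AD}. Let $\Hk$ be the space of $a$-harmonic functions on $\Z^d$ which are $o(|x|^{k+1})$. Almost surely, $\Hk$ has the dimension of the space of harmonic polynomials of degree at most $k$. Moreover, for all $r$ and all large $R$, every $u$ that is $a$-harmonic in $B_R$ satisfies $\inf_{p\in\Hk}\|u-p\|_{B_r}\leq C(a,k,r)R^{-k-1}\|u\|_{B_R}$.

\medskip
{\bf Notation.} The constants $C<\infty$ and $c>0$ depend only on $d$, on the law of $a$, and on the exponent $\alpha$ where one is present. We write $B_r=\{|x|\leq r\}$ and $A_{r,R}=\{r\leq|x|\leq R\}$. When speaking of lattice functions we identify a set with its lattice points, and we put $\|u\|_B=\max_B|u|$. The symbol $\nabla$ denotes forward differences, $\nabla^*$ its adjoint, and $D$ the continuum gradient. The energy is $\En(u)=\sum_\ed a(\ed)|\nabla u(\ed)|^2$. The indicator of a site, an edge or a set is written $\one$ with a subscript. For a matrix $X$ indexed by sites and a function $\Phi$ we set $X_\Phi=e^{-\Phi}Xe^\Phi$.

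\section{Main Results}

As in \cite{FO}, regularity of order $k$ is expressed through the distance to $\Hk$,
\[
\Exc_k(r):=\inf_{p\in\Hk}\|u-p\|_{B_r}.
\]

\begin{theorem}[Large-scale analyticity]\label{Analyticity}
Let $0<\alpha<1$. There is a random radius $r_*$ with $\Prob[r_*>r]\leq Ce^{-c\log^2r}$ for $r\geq 1$ such that the following holds almost surely with
\[
r_k:=\max\big\{r_*,\,(k+2)\log^C(k+2)\big\}.
\]
For all integers $k\geq0$, all $R\geq r\geq r_k$ and every $u$ that is $a$-harmonic in $B_R$,
\[
\Exc_k(r)\leq C^{k+1}\Big(\frac rR\Big)^{k+\alpha}\Exc_k(R).
\]
\end{theorem}

In particular, a solution bounded by one in $B_{Cr}$ agrees in $B_r$ with an entire solution of polynomial growth up to an error $\exp(-r/\log^Cr)$, for all large $r$. Theorem \ref{Analyticity} is dual to the case $\tau<0$ of the next result.

\begin{theorem}[Three-sphere inequality]\label{ThreeSphere}
With $\alpha$ and $r_k$ as above, let $k\geq0$ be an integer, let
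\begin{equation}\label{Tau}
\tau=k+\alpha\qquad\text{or}\qquad\tau=2-d-k-\alpha,
\end{equation}
and let $r\geq r_k$ and $R\geq4r$. Every $u$ that is $a$-harmonic in $A_{r,R}$ satisfies
\begin{equation}\label{Hadamard}
\big\||x|^{-\tau}u\big\|_{A_{r,R}}\leq C^{k+1}\big\||x|^{-\tau}u\big\|_{A_{r,2r}\cup A_{R/2,R}}.
\end{equation}
\end{theorem}

\begin{corollary}[Doubling inequality]\label{Doubling}
Let $\alpha=1/2$. There is a constant $\theta\in(0,1/2)$ with the following property. If $u$ is $a$-harmonic in $B_R$ and $\|u\|_{B_R}\leq e^k\|u\|_{B_{\theta R}}$, then
\[
\|u\|_{B_{2r}}\leq C^{k+1}\|u\|_{B_r}\qquad\text{for all }r\in[2r_k,\theta R].
\]
\end{corollary}

The radius $r_k$ cannot be replaced by $ck$; see Proposition \ref{Sharp} in the appendix. All these statements rest on the following estimate.

\begin{theorem}[Carleman estimate for $d$-superharmonic weights]\label{Carleman}
There is a constant $C_*$ with the following property. Let $R\geq C_*$, $0<\varepsilon\leq1$ and $\tau>0$ satisfy
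\begin{equation}\label{Range}
\min\{\tau,R/\tau\}\geq(\varepsilon^{-1}\log R)^{C_*}.
\end{equation}
Let $\varphi\in C^3(\R^d)$ be bounded by one together with its derivatives up to order three, and suppose that $\Delta_d\varphi\leq-\varepsilon$ on a set $U\subset[-1,1]^d$. Put $\Phi=\tau\varphi(\cdot/R)$. Then, with probability at least $1-e^{-\log^2R}$, every $u:\Z^d\to\R$ supported in $RU$ satisfies
\begin{equation}\label{CarlemanEq}
\max e^{-\Phi}|u|\leq e^{\varepsilon\tau}\max e^{-\Phi}|Lu|.
\end{equation}
\end{theorem}

For the Laplacian, the classical hypothesis on the weight is H\"ormander's condition \cite[Chapter 28]{Hor}:
\[
D^2\varphi(D\varphi,D\varphi)+D^2\varphi(\xi,\xi)<0\qquad\text{whenever }\xi\perp D\varphi,\ |\xi|=|D\varphi|.
\]
The average of the left-hand side over these $\xi$ is $\frac1{d-1}|D\varphi|^{4-d}\Delta_d\varphi$. Thus in a random medium the condition is needed only on average. For $d\geq3$ this has visible consequences.

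\begin{corollary}[Liouville principle beyond polynomial growth]\label{Liouville}
Almost surely, the following holds. Let $u$ be $a$-harmonic on $\Z^d$ with $u=O(\exp(|x|^\gamma))$. Then $u$ is constant in each of the following cases:
\begin{itemize}
\item[(i)] $\gamma<1$, and $u$ is bounded on the half-space $\{x_1<0\}$;
\item[(ii)] $\gamma<1-\frac1d$, and $u$ is bounded on a wedge $\{x_1<-N|x_2|\}$ for some $N>0$.
\end{itemize}
\end{corollary}

For the homogenized operator, (ii) is false in every dimension $d\geq3$; see again Proposition \ref{Sharp}.

The proofs proceed in the following steps.
\begin{itemize}
\item If $u$ violates \eqref{CarlemanEq}, then after normalization $g=\log^+(e^{-\Phi}|u|)$ is large somewhere. We show that raising the weight from $\Phi$ to $\Phi+g$ hardly increases the products of the largest singular values of the weighted Green function (Lemma \ref{Wegner}). This is the only place where \eqref{Holder} is used.
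\item Applied to the level sets of $g$, this shows that $g$ has controlled oscillation and is large on a sizeable set (Lemma \ref{Thick}).
\item By convexity, it also shows that $g$ has an almost nonpositive pairing with the local index of the weighted operator, that is, the density of its approximate cokernel minus that of its approximate kernel (Lemma \ref{Sign}).
\item The index is the divergence of a local current, which can be computed by homogenization on the scale of the wavelength. It is close to a positive multiple of $-\Delta_d\Phi$ in a weak sense (Lemma \ref{Index}). This contradiction proves Theorem \ref{Carleman}.
\item Radial weights, combined with a perturbative argument on scales $r\geq k^C$, give Theorem \ref{ThreeSphere}. The remaining results follow by duality and by a choice of barriers.
\end{itemize}

\section{A Carleman Estimate for Elliptic Equations with Random Coefficients}

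Throughout this section we are in the setting of Theorem \ref{Carleman}. We put
\[
\Lambda=\log R,\qquad Q=[-2R,2R]^d,\qquad\ell=c_0R/\tau,\qquad b=\lceil\ell\Lambda^2\rceil,
\]
where $c_0\leq1/4$ is a small constant. Thus $|D\Phi|\leq c_0/\ell$ and $|D^2\Phi|\leq c_0/(\ell R)$. The constant $C_*$ is chosen last, and no other constant depends on it. As $R$ is large, we freely absorb constants into powers of $R$ or $\Lambda$.

We call the cubes $\square_z=bz+[0,b)^d$, $z\in\Z^d$, \emph{blocks}, and write $\square_z^j$ for the union of the blocks $\square_{z'}$ with $|z'-z|_\infty\leq j$. For a function $g$, let $g^+(x)$ and $\tilde g(x)$ be its maximum and its mean over $\{|y-x|_\infty\leq b\}$, and let $\Osc(g)=\sum_z\osc_{\square_z^2}g$. Then
\begin{equation}\label{Smooth}
\sum_x\big(|g^+-g|+|\tilde g-g|+b|\nabla\tilde g|\big)\leq Cb^d\Osc(g).
\end{equation}

For a matrix $X$ indexed by a subset of $Q$, with singular values $s_1\geq s_2\geq\dots$, we set
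\[
\Pi_n(X)=\prod_{j\leq n}\max\{1,s_j(X)\}.
\]
Since $s_1\cdots s_n=\|\wedge^nX\|$, the largest modulus of a minor of order at most $n$ (the empty minor being $1$) lies between $R^{-Cn}\Pi_n(X)$ and $\Pi_n(X)$. Moreover,
\begin{equation}\label{Stable}
\Pi_n(X+Y),\ \Pi_n(XY),\ \Pi_n(YX)\leq(1+\|Y\|)^n\,\Pi_n(X).
\end{equation}

\subsection{Reduction to four lemmas}

Let $\Omega\subset Q$ and $V\geq1$. We say that $\Omega$ is \emph{$V$-good} if the following holds. Whenever $u:\Omega\to\R$ satisfies $|L^\Omega u|\leq Re^\Phi$ and $g:=\log^+(e^{-\Phi}|u|)\leq R$, we have
\begin{equation}\label{Good}
\Pi_n\big(G^\Omega_{\Phi+g}\big)\leq e^{C(n+V)\Lambda^3}\,\Pi_n\big(G^\Omega_\Phi\big)\qquad\text{for }1\leq n\leq|\Omega|.
\end{equation}
The constant is the one provided by the proof of the next lemma.

\begin{lemma}\label{Wegner}
A given set $\Omega\subset Q$ is $V$-good with probability at least $1-e^{-3V\Lambda^2}$.
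\end{lemma}

If \eqref{CarlemanEq} fails, then a multiple of $u$ satisfies
\begin{equation}\label{Bad}
\operatorname{supp}u\subset RU,\qquad|Lu|\leq e^\Phi,\qquad\max g=\varepsilon\tau,\quad\text{where }g:=\log^+(e^{-\Phi}|u|).
\end{equation}

\begin{lemma}\label{Thick}
Suppose that, for every $V$, each union of $V$ blocks contained in $Q$ is $V$-good. Then \eqref{Bad} implies
\[
\Osc(g)\leq\Lambda^C\tau^d\qquad\text{and}\qquad\sum_xg(x)\geq\Lambda^{-C}\varepsilon^{d+1}\tau R^d.
\]
\end{lemma}

To define the local index we replace $L$ by a bounded operator which acts on the scale $\ell$:
\[
P=\big(e^{-\ell^2L^Q}\big)_\Phi,\qquad K=1-P.
\]
By (F1) we have $\|K\|^2\leq\nu/2$ for a large constant $\nu$. For an integer $m$ with $\Lambda^4\leq m\leq\ell$ we set
\[
\rho_+(x)=(1-KK^*/\nu)^m(x,x),\qquad\rho_-(x)=(1-K^*K/\nu)^m(x,x).
\]
Both functions are nonnegative.

\begin{lemma}\label{Sign}
If $Q$ is $1$-good, then \eqref{Bad} implies
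\[
\sum_Q(\rho_+g-\rho_-g^+)\leq C\Lambda^3\sum_Q\rho_-+1.
\]
\end{lemma}

\begin{lemma}\label{Index}
Suppose that $\mathcal T\leq\ell^2$ on $Q$, and put $\eta=m^{-1/12}+m^3(\ell^{-1/2}+\tau^{-1/2})$. Then $\sum_Q\rho_-\leq C\eta\tau^d$. There is a vector field $J$ with $\rho_+-\rho_-=\nabla^*J$, and on $[-\frac32R,\frac32R]^d$ we have
\[
\rho_\pm\leq C\eta\ell^{-d},\qquad|J-J_0|\leq C\eta\ell^{1-d},\qquad\text{where }J_0:=c_d|D\Phi|^{d-2}D\Phi.
\]
Here $c_d$ is $(2\pi)^{1-d}$ times the volume of the unit ball of $\R^{d-1}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Carleman}]
There are at most $|Q|^V$ unions of $V$ blocks in $Q$. By Lemma \ref{Wegner}, (F3) and \eqref{Range}, the hypotheses of Lemmas \ref{Thick}--\ref{Index} therefore hold with probability at least $1-e^{-\Lambda^2}$. On this event, suppose that \eqref{Bad} holds for some $u$. By \eqref{Smooth} and the bound on $\Osc(g)$,
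\begin{align*}
\sum\tilde g\,\nabla^*J_0=\sum J_0\cdot\nabla\tilde g
&\leq\sum(\rho_+-\rho_-)\tilde g+\Lambda^C\eta\tau^d\\
&\leq\sum(\rho_+g-\rho_-g^+)+\Lambda^C\eta\tau^d\leq\Lambda^C\eta\tau^d.
\end{align*}
The map $\zeta\mapsto|\zeta|^{d-2}\zeta$ is locally $C^{1,1}$, and $\tilde g$ is supported within distance $Cb$ of $RU$. On its support we thus have
\[
\nabla^*J_0\geq c_d\tau^{d-1}R^{-d}(\varepsilon-Cb/R)\geq\tfrac12c_d\,\varepsilon\tau^{d-1}R^{-d}.
\]
Since $\tilde g\geq0$ and $\sum\tilde g=\sum g$, Lemma \ref{Thick} gives $\sum\tilde g\,\nabla^*J_0\geq\Lambda^{-C}\varepsilon^{d+2}\tau^d$. Hence $\varepsilon^{d+2}\leq\Lambda^C\eta$. This is false if we take $m$ to be the integer part of a large power of $\Lambda/\varepsilon$, and then take $C_*$ large.
\end{proof}

\subsection{The effect of raising the weight}

As in Wegner's estimate \cite{Weg}, we show that a certain event confines some of the random parameters to short intervals. Here the event confines many conductances at once, and this pays for a union bound over the values of $u$.

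\begin{proof}[Proof of Lemma \ref{Wegner}]
We write $L$ and $G$ for $L^\Omega$ and $G^\Omega$, extend functions by zero, and consider only edges meeting $\Omega$. Note that $|\Phi|\leq R$ and $0\leq G\leq CR^2$.

\emph{Step 1: Unlikely events.} A \emph{datum of size $n$} consists of a set $I\subset\Omega$ of $n$ sites, a set $S$ of at most $n$ edges, integers $\mu_x$ ($x\in I$) and $\mu_\ed$ ($\ed\in S$) in $[-3R,3R]$, and an integer $s\in[1,5R]$. There are at most $R^{Cn}$ data of size $n$. Given a datum, we define vectors in $\R^I$ by restriction to $I$:
\[
\mathcal F=\{e^{\mu_x}\one_x:x\in I\}\cup\{e^{\Phi(z)}G\one_z:z\in\Omega\},\qquad W_\ed=e^{\mu_\ed}G\nabla^*\one_\ed.
\]
We say that the datum \emph{occurs} if both of the following hold:
\begin{itemize}
\item[(a)] there is $u$ with $|Lu|\leq Re^\Phi$ on $\Omega$, $|u(x)|\leq e^{\mu_x}$ on $I$, and $|\nabla u(\ed)|\geq e^{\mu_\ed}$ on $S$;
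\item[(b)] for each $\ed\in S$ there is a linear form $\xi_\ed$ on $\R^I$ with $|\xi_\ed|\leq1$ on $\mathcal F$, with $\xi_\ed(W_\ed)=e^s$, and with $\xi_\ed(W_{\ed'})=0$ for the other $\ed'\in S$.
\end{itemize}
This condition on $a$ is semialgebraic, hence measurable. Suppose that the datum occurs for two fields $a$ and $a'$ which agree outside $S$. Take $u$ from (a) for the field $a$, and the forms $\xi'_\ed$ from (b) for the field $a'$. With primes referring to $a'$,
\[
u=G'L'u=G'Lu+\sum_{\ed\in S}(a'-a)(\ed)\,\nabla u(\ed)\,G'\nabla^*\one_\ed.
\]
We restrict this identity to $I$ and apply $\xi'_\ed$. The result is
\[
|(a'-a)(\ed)|\,e^s\leq|\xi'_\ed(u)|+|\xi'_\ed(G'Lu)|\leq n+R|\Omega|\leq R^C\qquad\text{for all }\ed\in S.
\]
Thus, given the conductances outside $S$, those in $S$ are confined to a cube of side $R^Ce^{-s}$. By \eqref{Holder}, the datum occurs with probability at most $R^{Cn}e^{-\beta s|S|}$. Summing over $n$ and over the data, we find that with probability at least $1-e^{-3V\Lambda^2}$ every datum which occurs satisfies
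\begin{equation}\label{Few}
\beta s|S|\leq4(n+V)\Lambda^2.
\end{equation}
From now on we work on this event.

\emph{Step 2: Bases of maximal volume.} Let $u$ and $g$ be as in the definition of goodness, so that $|u|\leq e^{2R}$, and let $I\subset\Omega$ have $n$ elements. Put $\mu_x=\lceil(\Phi+g)(x)\rceil$ for $x\in I$. For every edge with $|\nabla u(\ed)|\geq e^{-R}$ put $\mu_\ed=\lfloor\log|\nabla u(\ed)|\rfloor$ and define $W_\ed$ as above. Let $\mathcal D(s)>0$ be the largest modulus of the determinant of $n$ vectors taken from $\mathcal F\cup\{e^{-s}W_\ed\}_\ed$. Let $S_s$ be the set of edges used in a maximizing basis. Clearly $\mathcal D(s)\leq e^{|S_s|}\mathcal D(s+1)$.

By Cramer's rule, the coordinates of any vector of $\mathcal F$ in a maximizing basis have modulus at most one. The coordinate forms therefore satisfy (b) with $S=S_s$, while $u$ satisfies (a). So \eqref{Few} applies to $S_s$, and with $s_0=\lceil4R\rceil$
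\[
\log\frac{\mathcal D(0)}{\mathcal D(s_0)}\leq n+\sum_{s=1}^{s_0}\frac{4(n+V)\Lambda^2}{\beta s}\leq C(n+V)\Lambda^3.
\]
Each $e^{-s_0}W_\ed$ lies in the convex hull of $\pm\mathcal F$, so $\mathcal D(s_0)$ is attained by vectors from $\mathcal F$. If we divide the row $x$ by $e^{\mu_x}\geq e^{\Phi(x)}$, such a determinant is bounded in modulus by a minor of $G_\Phi$ of order at most $n$. Hence
\begin{equation}\label{Volume}
\mathcal D(0)\leq e^{C(n+V)\Lambda^3}\,\Pi_n(G_\Phi)\prod_{x\in I}e^{(\Phi+g)(x)}.
\end{equation}

\emph{Step 3: From edges to sites.} For any function $\chi$, with $\hat\chi(xy)=\chi(x)+\chi(y)$, one checks edge by edge that
\[
u\,L\chi=L(u\chi)+\chi\,Lu-\nabla^*(a\hat\chi\nabla u).
\]
This is a linearized form of the Liouville transformation between conductivities and potentials. We take $\chi=G\one_y$ and apply $G$:
\[
u(y)\,G\one_y=u\chi+G(\chi Lu)-\sum_\ed(a\hat\chi\nabla u)(\ed)\,G\nabla^*\one_\ed.
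\]
On $I$, the right-hand side is a linear combination of the vectors in $\mathcal F$ and the $W_\ed$, and the moduli of the coefficients sum to at most $R^C$. Indeed, the edges with $|\nabla u(\ed)|<e^{-R}$ can be expressed through $\mathcal F$, because $e^{-R}\leq e^\Phi$. Now $e^{(\Phi+g)(y)}$ equals $|u(y)|$ or $e^{\Phi(y)}$. Therefore every column $e^{(\Phi+g)(y)}G\one_y$ is a combination of this kind, and by multilinearity any $n$ of these columns have a determinant of modulus at most $R^{Cn}\mathcal D(0)$. Together with \eqref{Volume}, this bounds all minors of $G_{\Phi+g}$ and proves \eqref{Good}.
\end{proof}

\subsection{Thickness of the level sets}

We bound the two sides of \eqref{Good} crudely. This gives a Caccioppoli-type inequality for $g$, to which a level set argument in the manner of De Giorgi applies.

\begin{proof}[Proof of Lemma \ref{Thick}]
\emph{Step 1: An upper bound.} We claim that for all $\Omega\subset Q$
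\begin{equation}\label{Upper}
\Pi_n(G^\Omega_\Phi)\leq R^{Cn}\exp\big(C\Lambda|\Omega|\ell^{-d}\big).
\end{equation}
Let $P_t=(e^{-tL^\Omega})_\Phi$. By (F1), $\|P_t\|\leq C$ for $t\leq\ell^2$, and the trace norm of $P_{\ell^2}$ is at most $\|P_{\ell^2/2}\|_{HS}^2\leq C|\Omega|\ell^{-d}$. Since $s_j(1-P_{\ell^2})\leq1+s_j(P_{\ell^2})$, any product of distinct singular values of $1-P_{\ell^2}$ (counted with multiplicity) is at most $\exp(C|\Omega|\ell^{-d})$. The eigenvalues of $P_{\ell^2}$ do not depend on $\Phi$ and lie in $[0,1-cR^{-2}]$. Hence
\[
-\log\det(1-P_{\ell^2})\leq C\Lambda\tr P_{\ell^2}\leq C\Lambda|\Omega|\ell^{-d}.
\]
The two bounds give $\Pi_n((1-P_{\ell^2})^{-1})\leq\exp(C\Lambda|\Omega|\ell^{-d})$. As $G^\Omega_\Phi=(1-P_{\ell^2})^{-1}\int_0^{\ell^2}P_t\,dt$, the claim follows from \eqref{Stable}.

\emph{Step 2: A lower bound.} Let $N$ be a large constant. Let $\square_z^N$, $z\in Z$, be $n$ disjoint and mutually nonadjacent cubes in $\Omega$, and let $x_z,y_z\in\square_z^2$. We claim that
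\begin{equation}\label{Lower}
\big|\det\big(G^\Omega(x_z,y_{z'})\big)_{z,z'\in Z}\big|\geq R^{-Cn}.
\end{equation}
Write $G^\Omega=\sum_zG^{\square_z^N}+\hat G$. For any $f$, the function $h=\hat Gf$ is $a$-harmonic in each cube, and so $\langle f,h\rangle=\En(h)$. In particular the symmetric matrix $\hat G$ is nonnegative. Given $\xi\in\R^Z$, put $f_1=\sum\xi_z\one_{x_z}$, $f_2=\sum\xi_z\one_{y_z}$ and $f=f_1-f_2$. By (F2),
\[
\En(h)=\sum_z\xi_z\big(h(x_z)-h(y_z)\big)\leq CN^{-c}(Nb)^{1-d/2}|\xi|\,\En(h)^{1/2}.
\]
By polarization $\langle f_1,\hat Gf_2\rangle\geq-\frac14\En(h)$. With the lower bound on the Green function in (F2) we obtain
\[
\langle f_1,G^\Omega f_2\rangle\geq(c-CN^{-c})(Nb)^{2-d}|\xi|^2.
\]
For large $N$, all singular values of the matrix in \eqref{Lower} are thus at least $R^{-C}$.

\emph{Step 3: Conclusion.} Let $w(z)=\max_{\square_z}g$. For $0\leq s<\varepsilon\tau$ let $V(s)\geq1$ be the number of $z$ with $w(z)>s$, and let $\Omega\subset Q$ be the union of the cubes $\square_z^{2N}$ over these $z$. It consists of at most $CV(s)$ blocks, so $|\Omega|\ell^{-d}\leq\Lambda^CV(s)$. Outside $\Omega$ we have $|u|\leq e^{\Phi+s}$. Hence $u_s=e^{-s}u|_\Omega$ satisfies $|L^\Omega u_s|\leq Ce^\Phi$, and \eqref{Good} holds with $g_s=(g-s)_+$ in place of $g$.

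If $g_s$ is not constant on $\square_z^2$, then $\square_z^N\subset\Omega$. Let $Z$ be the set of such $z$ in one residue class modulo $2N+2$, and let $x_z$ and $y_z$ be a minimum and a maximum point of $g_s$ in $\square_z^2$. The weight $\Phi$ varies by at most $C\Lambda^2$ on $\square_z^2$. With $n=|Z|\leq CV(s)$, the estimates \eqref{Lower}, \eqref{Good} and \eqref{Upper} give
\[
\sum_{z\in Z}\osc_{\square_z^2}g_s\leq\log\Pi_n(G^\Omega_{\Phi+g_s})+Cn\Lambda^2\leq\Lambda^CV(s).
\]
Summing over the classes, we get $\Osc(g_s)\leq\Lambda^CV(s)$. For $s=0$ this is the first assertion, as $V(0)\leq C\tau^d$.

The coarea formula and the isoperimetric inequality on $\Z^d$, applied to $(w-s)_+$, now yield
\[
Y(s):=\int_s^{\varepsilon\tau}V(s')^{1-1/d}\,ds'\leq C\Osc(g_s)\leq\Lambda^CV(s).
\]
Thus $-(Y^{1/d})'\geq\Lambda^{-C}$ almost everywhere on $(0,\varepsilon\tau)$, which implies $V(s)\geq\Lambda^{-C}(\varepsilon\tau-s)^d$. Integration gives $\sum_zw(z)\geq\Lambda^{-C}(\varepsilon\tau)^{d+1}$. Finally $\sum_xg\geq b^d(\sum_zw(z)-\Osc(g))$. The second assertion follows from \eqref{Range} and $b\tau\geq c_0R$.
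\end{proof}

\subsection{The sign of the index}

\begin{proof}[Proof of Lemma \ref{Sign}]
\emph{Step 1: $K^{-1}$ is a Green function up to a local term.} We write $L=L^Q$ and $G=G^Q$. With $F(z)=(1-e^{-z})^{-1}-z^{-1}$ we have
\[
K^{-1}=\ell^{-2}G_\Phi+F(\ell^2L)_\Phi.
\]
Let $h$ be a linear function with $|Dh|\leq2c_0/\ell$. For a complex unit vector $v$, expanding the weights gives
\[
|\langle v,(L_h-L)v\rangle|\leq Cc_0\ell^{-1}\En(v)^{1/2}+Cc_0^2\ell^{-2}.
\]
For small $c_0$, the numerical range of $\ell^2L_h$ thus lies in $\{|\arg(z+1)|\leq\pi/4,\ |z|\leq C\ell^2\}$. The resolvent is bounded by the inverse distance to the numerical range, and $F$ is holomorphic and bounded on $\{|\arg(z+2)|\leq\pi/4\}$. Cauchy's formula therefore gives $\|F(\ell^2L)_h\|\leq C\ell^2$. Optimizing in $h$, we find
\[
|F(\ell^2L)_\Phi(x,y)|\leq C\ell^2e^{-c_0|x-y|/\ell}.
\]
Let $B$ be the matrix obtained from $F(\ell^2L)_\Phi$ by deleting the entries with $|x-y|_\infty>b$, and put $X=\ell^{-2}G_\Phi+B$. Then $\|X-K^{-1}\|\leq R^Ce^{-c_0\Lambda^2}$. Hence $\tilde K=X^{-1}$ exists and satisfies $\|\tilde K-K\|\leq R^Ce^{-c_0\Lambda^2}$, and in particular $\|\tilde K\|^2\leq\nu$. It suffices to prove the lemma with $\tilde K$ in place of $K$ and without the term $+1$.

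The entries of $e^{-g^+}Be^g$ are bounded in modulus by those of $B$. Using \eqref{Stable} before and after \eqref{Good}, and then $s_j(X)\geq\nu^{-1/2}$, we obtain for every $n$
\begin{equation}\label{Raise}
\big\|\wedge^n(e^{-g^+}Xe^g)\big\|\leq R^{Cn}\Pi_n(G_{\Phi+g})\leq e^{Cn\Lambda^3}\Pi_n(X)\leq e^{Cn\Lambda^3}\|\wedge^nX\|.
\end{equation}

\emph{Step 2: Convexity.} Choose real orthonormal bases with $Xw_j=s_j(X)v_j$. By the three-lines theorem, the function $t\mapsto\log\|\wedge^n(e^{-tg^+}Xe^{tg})\|$ is convex. It is bounded below by
\[
\log\big|\det\big(\langle v_i,e^{-tg^+}Xe^{tg}w_j\rangle\big)_{i,j\leq n}\big|,
\]
with equality at $t=0$. Differentiating this lower bound at $t=0$, we deduce from \eqref{Raise} that
\[
\sum_{j\leq n}\big(\langle w_j,gw_j\rangle-\langle v_j,g^+v_j\rangle-C\Lambda^3\big)\leq0\qquad\text{for every }n.
\]
The numbers $\theta_j=(1-s_j(X)^{-2}/\nu)^m$ are nonnegative and nonincreasing. By summation by parts, the full sum stays nonpositive if its $j$th term is multiplied by $\theta_j$. This is the claim, since for $\tilde K$ we have $\rho_+=\sum\theta_jw_j^2$ and $\rho_-=\sum\theta_jv_j^2$.
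\end{proof}

\subsection{Computation of the index}

We use the classical expression of an index as the trace of the commutator with a parametrix.

\begin{proof}[Proof of Lemma \ref{Index}]
\emph{Step 1: The current.} We extend the kernel of $P$ by zero, so that $K=1-P$ acts on $\ell^2(\Z^d)$. Put
\[
E=1-K^*K/\nu,\qquad E'=1-KK^*/\nu,\qquad M=\nu^{-1}\sum_{i<m}E^iK^*.
\]
Then $MK=1-E^m$ and $KM=1-E'^m$. For every finitely supported $f$ we thus have
\[
\sum(\rho_+-\rho_-)f=\tr\big((Kf-fK)M\big)=\sum_y\sum_{z\neq0}j(y,z)\big(f(y+z)-f(y)\big),
\]
where $j(y,z)=-P(y,y+z)M(y+z,y)$. For each $z$ we fix a shortest lattice path from $0$ to $z$. Let $\Gamma_i(z)$ be the set of the $|z_i|$ sites $v$ for which the path uses the edge between $v$ and $v+e_i$. Telescoping along the paths shows that $\rho_+-\rho_-=\nabla^*J$ with
\begin{equation}\label{Current}
J_i(x)=\sum_{z\neq0}\operatorname{sgn}(z_i)\sum_{v\in\Gamma_i(z)}j(x-v,z).
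\end{equation}

\emph{Step 2: Homogenization at a frozen weight.} Fix $x_0\in Q$ and put
\[
\zeta=D\Phi(x_0),\qquad\omega(y)=1+|y-x_0|/\ell,\qquad\delta=\ell^{-1/2}+\big(1+\dist(x_0,Q^c)/\ell\big)^{-1}.
\]
Let $\bar P(x,y)=\bar p_{\ell^2}(y-x)e^{\zeta\cdot(y-x)}$. A bar will denote the objects built from the convolution operator $\bar P$ instead of $P$; we may assume $\|\bar K\|^2\leq\nu$. For all $x,y\in\Z^d$ we have
\begin{equation}\label{Kernels}
\begin{aligned}
(|P|+|\bar P|)(x,y)&\leq C\ell^{-d}e^{-c|x-y|/\ell},\\
|P-\bar P|(x,y)&\leq C\delta\,\omega(y)\,\ell^{-d}e^{-c|x-y|/\ell}.
\end{aligned}
\end{equation}
The first bound follows from (F1). For the second, put $\rho=\dist(y,Q^c)$ and note that $\delta\omega(y)\geq(1+\rho/\ell)^{-1}$. So we may assume $\rho\geq\ell$. There are then three errors. By the strong Markov property, the Dirichlet heat kernel differs from $p_{\ell^2}(x,y)$ by at most
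\[
\sup_{t\leq\ell^2,\ z\notin Q}p_t(z,y)\leq C\ell^{-d}e^{-\rho/(2\ell)},
\]
and we take the geometric mean of this bound and (F1). The passage from $p_{\ell^2}$ to $\bar p_{\ell^2}$ is (F3). Finally,
\[
|\Phi(y)-\Phi(x)-\zeta\cdot(y-x)|\leq C(\ell/R)\,\omega(y)\,(1+|x-y|/\ell)^2,
\]
and $\ell/R\leq C\delta$. This proves \eqref{Kernels}.

Since $\omega(x)\leq\omega(y)(1+|x-y|/\ell)$, the bounds \eqref{Kernels} are preserved under adjoints and products. They therefore hold for the pair $H,\bar H$, where $H=E-(1-1/\nu)=(P+P^*-P^*P)/\nu$. We claim that
\begin{equation}\label{Frozen}
|X-\bar X|(x,y)\leq Cm^3\delta\,\omega(y)\,\ell^{-d}\qquad\text{for }X\in\{E^m,E'^m,M\}.
\end{equation}
We use the norm $\|f\|_*=\ell^{d/2}\|f\|_2+\ell^d\|f\|_\infty$. The powers of $E$ are uniformly bounded in this norm, because $\|E\|\leq1$ on $\ell^2$ and $\|Ef\|_\infty\leq(1-1/\nu)\|f\|_\infty+C\ell^{-d/2}\|f\|_2$.

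For $i\leq m$, the Fourier symbols of $\bar E^i$ and $\bar E^i\bar K^*$ are $Cm$-Lipschitz functions of the symbol of $\bar P$. We subtract the values of these functions at zero and apply Plancherel's theorem to the resulting symbols and their gradients. This shows that $v=\bar E^i\one_y$ and $v=\bar E^i\bar K^*\one_y$ have the form $t\one_y+v'$, with $|t|\leq1$ and $\|\omega v'\|_2\leq Cm\,\omega(y)\ell^{-d/2}$. By \eqref{Kernels} and Young's inequality,
\[
\|(H-\bar H)v\|_*\leq Cm\delta\,\omega(y),\qquad\|(K^*-\bar K^*)\one_y\|_*\leq C\delta\,\omega(y).
\]
Now \eqref{Frozen} for $E^m$ and $M$ follows from $E^i-\bar E^i=\sum_{l<i}E^l(H-\bar H)\bar E^{i-1-l}$. The case of $E'^m$ is symmetric.

The symbol of $\bar P$, which is computed in Step 3, has $L^1$-norm at most $C\ell^{-d}$. By the Lipschitz property, $|\bar M(x,y)|\leq Cm^2\ell^{-d}$ for $x\neq y$. Hence
\[
|j-\bar\jmath|(y,z)\leq Cm^3\delta\,\omega(y)\,\ell^{-2d}e^{-c|z|/\ell}.
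\]
In view of \eqref{Current} and \eqref{Frozen} we arrive at
\begin{equation}\label{Compare}
\ell^d|\rho_\pm(x_0)-\bar\rho_\pm|+\ell^{d-1}|J(x_0)-\bar J|\leq Cm^3\delta,\qquad\bar J=\sum_zz\,\bar K(0,z)\bar M(z,0).
\end{equation}

\emph{Step 3: The constant-coefficient problem.} Put
\[
\sigma(\xi)=1-e^{q},\qquad q=\bar a\ell^2(\zeta+i\xi)\cdot(\zeta+i\xi),\qquad\Theta=(1-|\sigma|^2/\nu)^m.
\]
By Poisson summation, the symbol $\sum_z\bar K(0,z)e^{i\xi\cdot z}$ and its $\zeta$-gradient agree on $[-\pi,\pi]^d$ with $\sigma$ and $D_\zeta\sigma$ up to $Ce^{-c\ell^2}$. Up to errors of at most $Cm^2e^{-c\ell^2}$, which are negligible, we therefore have
\[
\bar\rho_\pm=\int_{[-\pi,\pi]^d}\Theta\,\frac{d\xi}{(2\pi)^d},\qquad\bar J=\int_{\R^d}(1-\Theta)\frac{D_\zeta\sigma}{\sigma}\,\frac{d\xi}{(2\pi)^d}.
\]
On the set $\{|\sigma|\leq m^{-1/4}\}$ we have $\big||\ell\xi|^2-|\ell\zeta|^2\big|\leq Cm^{-1/4}$, so its measure is at most $Cm^{-1/4}\ell^{-d}$. Outside this set $\Theta\leq e^{-\sqrt m/\nu}\leq e^{-\Lambda^2/\nu}$. Thus $\bar\rho_\pm\leq Cm^{-1/4}\ell^{-d}$.

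To evaluate $\bar J$, rotate the coordinates so that $\zeta=se_1$ with $0\leq s\leq c_0/\ell$, and write $\xi=(\xi_1,\xi')$. Then
\[
q=\bar a\ell^2(s-|\xi'|+i\xi_1)(s+|\xi'|+i\xi_1),
\]
and the last factor has modulus at least $|\zeta+i\xi|$. For small $c_0$, the number $q$ keeps a distance of at least one from $2\pi i\Z\setminus\{0\}$. Consequently
\[
\Big|\frac{D_\zeta\sigma}{\sigma}\Big|\leq\frac{Ce^{-c\ell^2|\xi|^2}}{\big|s-|\xi'|+i\xi_1\big|}.
\]
As a function of $\ell\xi$, the right-hand side is bounded by $C\ell$ in $L^1\cap L^{3/2}$. By H\"older's inequality, the term with $\Theta$ contributes at most $Cm^{-1/12}\ell^{1-d}$ to $\bar J$.

In the remaining integral, the components orthogonal to $e_1$ vanish by symmetry. For fixed $\xi'$ let $f(w)=1-\exp(\bar a\ell^2(w^2-|\xi'|^2))$. This function is even, it tends to $1$ at both ends of the strip $|\operatorname{Re}w|\leq s$, and its only possible zeros in the strip are $\pm|\xi'|$. The argument principle gives, for almost every $\xi'$,
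\[
\int_\R\frac{f'}{f}(s+i\xi_1)\,\frac{d\xi_1}{2\pi}=\one_{\{|\xi'|<s\}}.
\]
Integration in $\xi'$ yields $|\bar J-c_d|\zeta|^{d-2}\zeta|\leq Cm^{-1/12}\ell^{1-d}$.

The lemma now follows from \eqref{Compare}. Indeed, $\delta\leq\ell^{-1/2}+C\tau^{-1}$ for $x_0\in[-\frac32R,\frac32R]^d$, and the mean of $\delta$ over $x_0\in Q$ is at most $\ell^{-1/2}+C\tau^{-1/2}$.
\end{proof}

\section{Large-Scale Analyticity and Unique Continuation for Elliptic Equations with Random Coefficients}

\subsection{The three-sphere inequality}

In this subsection $\tau$ is as in \eqref{Tau} and $\kappa=k+d$. We treat high and low frequencies separately. As is customary for Carleman estimates, we bend the logarithmic weight slightly:
\[
\Psi(x)=\tau\log|x|-\frac{|\tau|}{\log|x|}.
\]

\begin{lemma}\label{High}
There are a constant $C_1$ and a random radius $r_*$ with $\Prob[r_*>r]\leq Ce^{-c\log^2r}$ such that the following holds. Let $|x_0|\geq r_*$ and
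\begin{equation}\label{HighRange}
\log^{C_1}|x_0|\leq|\tau|\leq|x_0|/\log^{C_1}|x_0|.
\end{equation}
If $u$ is $a$-harmonic and not identically zero in $A_{|x_0|/2,2|x_0|}$, then the maximum of $e^{-\Psi}|u|$ over this annulus is not attained at $x_0$.
\end{lemma}

We enlarge $r_*$ so that it exceeds a large constant and so that $\mathcal T(y)\leq|y|$ whenever $|y|\geq r_*$. By (F3) the tail bound is preserved.

\begin{lemma}\label{Low}
There is a constant $C_2$ such that, for $r\geq\max\{r_*,\kappa^{C_2}\}$ and $R\geq 4r$, the inequality \eqref{Hadamard} holds with $\kappa^C$ in place of $C^{k+1}$.
\end{lemma}

Lemma \ref{Low} is a perturbation of the Euclidean statement and is proved in Appendix \ref{AppLow}.

\begin{proof}[Proof of Theorem \ref{ThreeSphere}]
We take the exponent in the definition of $r_k$ to be $C_1+1$ and put $\rho=\kappa^{C_2}$. If $r\geq\rho$, Lemma \ref{Low} applies. Otherwise $r_*\leq r<\rho$, so that $\kappa$ is large, and \eqref{HighRange} holds whenever $r\leq|x_0|\leq\rho^3$.

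Let $Y$ be the norm on the right-hand side of \eqref{Hadamard}. Let $X=\|e^{-\Psi}u\|_{A_{r,R}}$, which we may assume to be positive, be attained at $x_0$. Since $|x|^{-\tau}\leq e^{-\Psi}\leq e^{|\tau|}|x|^{-\tau}$, it suffices to bound $X$, and we are done if $x_0\in A_{r,2r}\cup A_{R/2,R}$. If not, Lemma \ref{High} forces $|x_0|>\rho^3$. Lemma \ref{Low} on $A_{\rho,R}$ then gives
\[
X\leq e^{|\tau|/(3\log\rho)}|x_0|^{-\tau}|u(x_0)|\leq e^{|\tau|/(3\log\rho)}\kappa^C\Big(Y+e^{-|\tau|/(2\log\rho)}X\Big).
\]
For large $\kappa$ the coefficient of $X$ on the right is at most $1/2$. Hence $X\leq C^{k+1}Y$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{High}]
Fix $x_0$ with $|x_0|$ large and $\tau$ subject to \eqref{HighRange}. Put $R=2|x_0|$, $t_0=\log|x_0|$ and
\[
f(t)=\tau(t-t_0)-|\tau|\Big(\frac1t-\frac1{t_0}\Big)+\frac{|\tau|}{2t_0^3}(t-t_0)^2.
\]
For $|t-t_0|\leq1$ we have $|f'|\geq|\tau|/2$ and $f''\leq-|\tau|/(2t_0^3)$, while $f$ and its first three derivatives are bounded by $C|\tau|$. Moreover,
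\[
\Delta_d\big(f(\log|x|)\big)=(d-1)|x|^{-d}\big(|f'|^{d-2}f''\big)(\log|x|).
\]
On $A_{R/4,R}$ the function $f(\log|x|)$ therefore coincides with a weight $\Phi=C|\tau|\varphi(\cdot/R)$ which is admissible in Theorem \ref{Carleman}. Here $U=A_{1/3,2/3}$ and $\varepsilon=c't_0^{-3}$, for any small enough constant $c'$. Condition \eqref{Range} holds if $C_1$ is large.

Suppose that the maximum is attained at $x_0$, and normalize $u(x_0)=1$. Then $|u|\leq\exp(\Phi-c|\tau|t_0^{-3})$ within distance two of the boundary of $RU$. The estimate \eqref{CarlemanEq} for $\one_{RU}u$ gives $1\leq C\exp((Cc'-c)|\tau|t_0^{-3})$, which is false for small $c'$. So the assertion fails for this pair $(x_0,\tau)$ with probability at most $e^{-\log^2|x_0|}$. There are at most $2|x_0|$ values of $\tau$ for each $x_0$, and a union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Doubling}]
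For $2r_k\leq r\leq\rho\leq R$ we have
\begin{equation}\label{ThreeBall}
\|u\|_{B_\rho}\leq\Big(\frac{C_3\rho}{r}\Big)^{k+1/2}\|u\|_{B_r}+\Big(\frac{C_3\rho}{R}\Big)^{k+1/2}\|u\|_{B_R}
\end{equation}
with a constant $C_3\geq2$. This is trivial if $R<2r$, and otherwise it follows from Theorem \ref{ThreeSphere} on $A_{r/2,R}$. Let $\theta=1/(4eC_3)$ and take $\rho=\theta R$. By the hypothesis the last term can be absorbed, and we get $\|u\|_{B_R}\leq2e^k(R/r)^{k+1/2}\|u\|_{B_r}$. Inserting this into \eqref{ThreeBall} with $\rho=2r$ proves the claim.
\end{proof}

\subsection{The excess-decay estimate}

We use the duality between growing and decaying solutions, which for fixed order also underlies the multipole expansions of \cite{BGO}.

\begin{proof}[Proof of Theorem \ref{Analyticity}]
We may assume $R\geq12r$. Since we may subtract any element of $\Hk$ from $u$, it suffices to prove the estimate with $\|u\|_{B_R}$ in place of $\Exc_k(R)$. By duality, $\Exc_k(r)=\langle f,u\rangle$ for some $f$ which is supported in $B_r$, satisfies $\sum|f|\leq1$ and annihilates $\Hk$. In particular $\sum f=0$. For a large radius $S$ let $v=G^{B_S}f$.

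We first bound $v$ on $A_{3r,6r}$. The function $h=v-G^{B_{2r}}f$ is $a$-harmonic in $B_{2r}$ and equals $v$ outside. By (F2),
\[
\En(h)=\langle f,h\rangle\leq\osc_{B_r}h\leq Cr^{1-d/2}\En(h)^{1/2}.
\]
Using (F2) along a chain of balls, we infer that $v$ has oscillation at most $Cr^{2-d}$ on $A_{3r,6r}$. If $v$ had a strict sign there, then by the maximum principle it would have that sign in $A_{3r,S}$. Its total flux out of $B_S$ would not vanish, in contradiction to $\sum f=0$. Hence $\|v\|_{A_{3r,6r}}\leq Cr^{2-d}$.

For $x\in A_{S/4,S/2}$, the function $G^{B_S}(x,\cdot)$ is $a$-harmonic and bounded by $CS^{2-d}$ in $B_{S/8}$. As $f$ annihilates $\Hk$, (F4) gives $|v(x)|\leq C(a,k,r)S^{1-d-k}$. We apply Theorem \ref{ThreeSphere} to $v$ on $A_{3r,S/2}$ with $\tau=2-d-k-\alpha$. The contribution of the outer layer is $O(S^{\alpha-1})$. For large $S$ we conclude that
\[
\|v\|_{A_{R/4,R}}\leq C^{k+1}(r/R)^{k+\alpha}R^{2-d}.
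\]
Let $\chi$ be a cutoff for $B_{R/2}$ in $B_{2R/3}$. Summation by parts and Caccioppoli's inequality give
\begin{align*}
\langle f,u\rangle=\sum\chi\,(uLv-vLu)&=\sum_{\text{edges }xy}a(xy)\big(\chi(x)-\chi(y)\big)\big(v(x)u(y)-u(x)v(y)\big)\\
&\leq CR^{d-2}\|v\|_{A_{R/4,R}}\|u\|_{B_R},
\end{align*}
and the theorem follows.
\end{proof}

\subsection{Proof of the Liouville principle}

We need barriers, which are constructed in Appendix \ref{AppBarrier}.

\begin{lemma}\label{Barrier}
Let $W$ be the half-space of Corollary \ref{Liouville} and $0<\gamma_1<1$, or let $W$ be the wedge and $0<\gamma_1<1-\frac1d$. Then there is a function $\varphi$, homogeneous of degree $\gamma_1$, which in a neighborhood of $\R^d\setminus(W\cup\{0\})$ is smooth and positive and satisfies $\Delta_d\varphi<0$.
\end{lemma}

\begin{proof}[Proof of Corollary \ref{Liouville}]
It suffices to consider countably many $\gamma>0$ and $N$, so we fix them, together with an exponent $\gamma_1>\gamma$ as in Lemma \ref{Barrier}. Constants may depend on these parameters. By stationarity we may translate, and thus assume that $|u|\leq1$ within distance two of $W$. Bounded solutions are constant by Harnack's inequality, so suppose that $n(R):=\log\|u\|_{B_R}\to\infty$.

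We first show that $n(R)\geq R^c$ for large $R$. By the Borel--Cantelli lemma, the minimal radius $r_*$ at the point $-Re_1$ is $o(R)$ along the integers. We apply \eqref{ThreeBall} around this point with the radii $cR$, $2R$ and $CR$, the smallest ball lying in $W$. For large $R$ and all $k\leq R^{\gamma_1}$ this gives
\[
e^{n(R)}\leq C^{k+1}+e^{-k}e^{n(CR)}.
\]
Taking $k=\lfloor c\,n(R)\rfloor$ we get $n(CR)\geq(1+c)n(R)$, and the claim follows by iteration.

Let $0<\theta\leq1/2$ and $U=\{x\in\R^d:|x|\leq1\}\setminus W$. As $W$ is a convex cone containing $-e_1$, the function $\varphi_\theta=\varphi(\cdot+\theta e_1)$ is smooth, positive and strictly $d$-superharmonic near the compact set $U$. On $U$ it satisfies $\varphi_\theta\geq2c_1$ for $|x|=1$ and $\varphi_\theta\leq C\theta^{\gamma_1}$ for $|x|\leq\theta$, with constants independent of $\theta$. After extension and division by a constant depending on $\theta$, it is admissible in Theorem \ref{Carleman} for every small $\varepsilon$. By the Borel--Cantelli lemma, \eqref{CarlemanEq} holds with the weight $\Phi=t\varphi_\theta(\cdot/R)$ and the constant $\exp(\theta^{\gamma_1}t)$ for all large integers $R$ and all integers $t\in[R^c,R^{\gamma_1}]$.

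We take $t=\lceil n(2R)/c_1\rceil$. Then $|L(\one_{RU}u)|\leq Ce^\Phi$, and hence
\[
n(\theta R)\leq C\theta^{\gamma_1}n(2R)\qquad\text{for all large integers }R.
\]
Choose $\theta=2/j$ with a large integer $j$. Then $n(j\rho)\geq2j^\gamma n(\rho)$ along $\rho=2j^i$ for all large $i$. This contradicts $n(\rho)=O(\rho^\gamma)$.
\end{proof}

\appendix

\section{The Three-Sphere Inequality at Low Frequencies}\label{AppLow}

\begin{proof}[Proof of Lemma \ref{Low}]
\emph{Step 1: The Euclidean estimate.} We recall the classical argument for
\begin{equation}\label{Euclid}
\sup|x|^{-\tau}|w|\leq\kappa^C\sup|x|^{2-\tau}|\Delta w|\qquad\text{for }w\in C_c^\infty(\R^d\setminus\{0\}).
\end{equation}
By the Kelvin transform and scaling, it suffices to consider $\tau=k+\alpha$ and $|x|=1$. Let $\Gamma$ be the fundamental solution of $\Delta$, and let $\Gamma_j(x,y)$ be the term of degree $j$ in the Taylor series of $\Gamma(x-y)$ at $x=0$. It is harmonic in $y\neq0$, and $|\Gamma_j|\leq C(1+j)^d|y|^{2-d-j}$, with an extra factor $|\log|y||$ if $d=2$ and $j=0$. Thus
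\[
w(x)=\int\Big(\Gamma(x-y)-\sum_{j\leq k}\Gamma_j(x,y)\Big)\Delta w(y)\,dy.
\]
For $|y|\geq1+1/\kappa$ the kernel is the tail of the series and is at most $\kappa^C|y|^{1-d-k}$. For $|y|\leq1+1/\kappa$ we have $|y|^k\leq e$ and estimate the terms separately. In both regions the integral against $|y|^{k+\alpha-2}$ is at most $\kappa^C$, because $0<\alpha<1$.

\emph{Step 2: A nearly harmonic approximation.} Let $X$ and $Y$ be the norms on the left and on the right of \eqref{Hadamard}, and let $[x]$ be a lattice point closest to $x$. We construct a smooth function $w$ with
\begin{equation}\label{Approx}
|w(x)-u([x])|+|x|^2|\Delta w(x)|\leq\kappa^Cr^{-1/5}X|x|^\tau\qquad\text{on }A_{5r/4,4R/5}.
\end{equation}
Cover this annulus by boundedly overlapping balls $B^i$ with centers $x_i$ in it and radii $\rho_i=|x_i|/(100\kappa)$. Choose them so that there is a subordinate partition of unity $\chi_i$ on the scale $\rho_i$. On $5B^i$ we have $|u|\leq CX_i$, where $X_i=X|x_i|^\tau$. Put $t_i=\rho_i^2/\log^4|x_i|$, which exceeds $2|x_i|$ if $C_2$ is large, and
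\[
h_i(t,x)=\sum_{y\in4B^i}\bar p_t(x-y)u(y)\qquad\text{for }t_i\leq t\leq2t_i.
\]
Then $|D^jh_i|\leq CX_it_i^{-j/2}$ for $j\leq4$. For a lattice point $x\in3B^i$, optional stopping and (F1) show that $\sum_{y\in4B^i}p_t(x,y)u(y)$ differs from $u(x)$ by at most $CX_ie^{-c\log^2|x_i|}$. With (F3) and the gradient bound we get
\[
|h_i(t,x)-u([x])|\leq CX_it_i^{-1/4}\qquad\text{for all }x\in2B^i,\ t\in[t_i,2t_i].
\]
We interpolate in $t$ between this bound and $|\partial_t^2h_i|\leq CX_it_i^{-2}$. Since $\partial_th_i=\bar a\Delta h_i$, the function $w_i=h_i(t_i,\cdot)$ satisfies $|\Delta w_i|\leq CX_it_i^{-9/8}$ on $B^i$. Interpolation in $x$ likewise gives $|D(w_i-w_j)|\leq CX_it_i^{-5/8}$ on $B^i\cap B^j$. Hence $w=\sum\chi_iw_i$ satisfies $|\Delta w|\leq CX_it_i^{-9/8}$ on the part of the annulus in $B^i$, and \eqref{Approx} follows.

\emph{Step 3: Conclusion.} Let $\chi$ be a smooth cutoff for $A_{7r/4,3R/5}$ in $A_{3r/2,2R/3}$. By \eqref{Approx} and the interior gradient estimate on balls of radius $c|x|/\kappa$, we have on the support of $D\chi$
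\[
|w|+|x||Dw|\leq\kappa^C(Y+r^{-1/5}X)|x|^\tau.
\]
Applying \eqref{Euclid} to $\chi w$ gives $X\leq\kappa^C(Y+r^{-1/5}X)$. The last term is absorbed if $C_2$ is large.
\end{proof}

\section{Barriers and Counterexamples}\label{AppBarrier}

The barrier for the wedge comes from the known homogeneous $p$-harmonic functions in the plane \cite{Aro}, with $p=d$.

\begin{proof}[Proof of Lemma \ref{Barrier}]
For the half-space, let $\varrho=x_1$ and $\varphi_0=\varrho^{\gamma_1}$ on $\{x_1>0\}$.

For the wedge, let $(\varrho,\vartheta)$, $|\vartheta|<\pi$, be polar coordinates for $(x_1,x_2)$. Choose $\gamma_2>\gamma_1$ such that $\mu:=(d-1)\gamma_2-(d-2)$ lies in $(0,1/d)$. This is possible because $\gamma_1<1-1/d$. A computation shows that $h=\varrho^{\gamma_2}\exp(-\gamma_2\int_0^\vartheta y)$ satisfies $\Delta_dh=0$ provided that
\[
y'=\frac{(1+y^2)\big(\mu+(\mu+d-2)y^2\big)}{1+(d-1)y^2},\qquad y(0)=0.
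\]
The solution exists as long as $|\vartheta|$ is less than
\[
\int_0^\infty\Big(\frac1{1+y^2}+\frac{1-\mu}{\mu+(\mu+d-2)y^2}\Big)dy=\frac\pi2\Big(1+\frac{1-\mu}{\sqrt{\mu(\mu+d-2)}}\Big),
\]
and this number exceeds $\pi$ since $\mu<1/d$. We put $\varphi_0=h^{\gamma_1/\gamma_2}$.

In both cases $\varphi_0$ is positive on its domain, where it satisfies
\[
c\varrho^{\gamma_1-1}\leq|D\varphi_0|\leq C\varrho^{\gamma_1-1},\qquad|D^2\varphi_0|\leq C\varrho^{\gamma_1-2},\qquad|D\varphi_0|^{2-d}\Delta_d\varphi_0\leq-c\varrho^{\gamma_1-2},
\]
with constants depending on $\gamma_1$. For $0<\delta<1$, the map $x\mapsto x+\delta|x|e_1$ sends $\R^d\setminus(W\cup\{0\})$ into this domain. Its derivative differs from the identity by at most $\delta$, its second derivative is at most $C\delta/|x|$, and $\varrho\leq2|x|$ at the image of $x$. By the chain rule, $\varphi(x)=\varphi_0(x+\delta|x|e_1)$ has the required properties for small $\delta$.
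\end{proof}

\begin{proposition}\label{Sharp}
\textup{(i)} Almost surely, for all large $k$, Corollary \ref{Doubling} is false with $ck$ in place of $r_k$.

\textup{(ii)} For every $\gamma\in(1/2,1)$ there is a nonconstant harmonic function on $\R^d$ which is $O(\exp(|x|^\gamma))$ and bounded on a wedge.
\end{proposition}

\begin{proof}
(i) By (F4), $\dim\mathcal H_j\geq cj^{d-1}$. The restriction of an $a$-harmonic function to $B_r$ is determined by at most $Cr^{d-1}$ boundary values. Hence some $u\in\mathcal H_j\setminus\{0\}$ vanishes on $B_{cj}$. Let $j=\lfloor c'k\rfloor$ with a small constant $c'$. Since $u=o(|x|^{j+1})$, there are arbitrarily large $R$ with $\|u\|_{B_R}\leq e^k\|u\|_{B_{\theta R}}$. A doubling inequality down to the radius $cj$ would force $u\equiv0$.

(ii) The Mittag-Leffler function $E(z)=\sum_nz^n/\Gamma(1+n/\gamma)$ is $O(\exp(|z|^\gamma))$ and is bounded in the sector $\pi/(2\gamma)\leq|\arg z|\leq\pi$. Take $\operatorname{Re}E(x_1+ix_2)$.
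\end{proof}

\end{document}
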